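\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{esint}
\usepackage{geometry}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=red,linkcolor=blue,linktocpage]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{teo}[lemma]{Theorem}

\theoremstyle{definition}
\newtheorem{oss}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}

\title[The Calder\'on-Zygmund range for the $p-$Laplacian]{The optimal Calder\'on-Zygmund range\\ for the natural gradient of the $p-$Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $U$ be a local weak solution of $-\Delta_p U=f$, with $p>2$, in any dimension. We show that $|\nabla U|^{(p-2)/2}\,\nabla U$ is locally in $W^{1,2r/p'}$ whenever $f$ is locally in the Triebel-Lizorkin space $F^{(p-2)/p}_{r,\infty}$ and $1\le r<p/(p-2)$. The smoothness required of $f$, the upper bound on $r$ and the resulting exponent are all optimal. The corresponding estimate is invariant under scaling.
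\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{The problem}
Let $\Omega\subset\R^N$ be open, $N\ge 2$, and let $p>2$ and $p'=p/(p-1)$. The second order regularity of the solutions of
\begin{equation}
\label{plap}
-\Delta_p U:=-\dive(|\nabla U|^{p-2}\,\nabla U)=f,\qquad \mbox{ in }\Omega,
\end{equation}
is usually expressed through the {\it natural gradient}
\[
\V:=|\nabla U|^\frac{p-2}{2}\,\nabla U.
\]
Uhlenbeck \cite{Uh} showed that $\V\in W^{1,2}_\loc$ when $f\equiv 0$. Brasco and Santambrogio \cite{BS} reached the same conclusion for $f\in W^{s,p'}_\loc$ with $s>(p-2)/p$, and showed that it can fail for $s<(p-2)/p$. The limit case $s=(p-2)/p$ was recently settled by Kim \cite{Kim}.

For the Laplacian, the $L^2$ estimate of the Hessian is one member of a family of $L^q$ estimates. It is thus natural to ask for which $q$, and for which $f$, one has $\V\in W^{1,q}_\loc$. There is an obstruction that no smoothness of $f$ can remove. The function $U(x)=-|x_1|^{p'}/p'$ solves \eqref{plap} with $f\equiv 1$, and $|\nabla \V|\simeq |x_1|^{p'/2-1}$ is locally in $L^q$ only for
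\begin{equation}
\label{soglia}
q<\frac{2\,(p-1)}{p-2}.
\end{equation}
We prove that every exponent below this threshold is attained, in every dimension and under an optimal assumption on $f$.

\subsection{The main result}
The space $F^s_{r,\infty}$ and the sharp maximal function $f^\sharp_{s,B}$ are defined in Section \ref{sec:2}. For the moment it is enough to know that $F^s_{r,\infty}$ contains $W^{s,r}$, and that $\|f^\sharp_{s,B}\|_{L^r(B)}\le C\,[f]_{W^{s,r}(B)}$.

\begin{teo}
\label{teo:main}
Let $p>2$ and
\[
s=\frac{p-2}{p},\qquad 1\le r<\frac{p}{p-2},\qquad q=\frac{2\,r}{p'}.
\]
If $U\in W^{1,p}_\loc(\Omega)$ is a local weak solution of \eqref{plap} with $f\in F^{s}_{r,\infty,\loc}(\Omega)$, then
\[
\V\in W^{1,q}_\loc(\Omega;\R^N)\qquad \mbox{ and }\qquad \nabla U\in W^{\frac{2}{p},(p-1)\,r}_\loc(\Omega;\R^N).
\]
For all concentric balls $B_\rho\Subset B_R\Subset\Omega$ we have
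\begin{equation}
\label{stima}
\int_{B_\rho}|\nabla \V|^q\,dx\le \frac{C}{(R-\rho)^q}\int_{B_R}|\V|^q\,dx+C\int_{B_R}\big(f^\sharp_{s,B_R}\big)^r\,dx,
\end{equation}
with $C=C(N,p,r)>0$.
\end{teo}

The choice $r=p'$ gives $q=2$, while $r\nearrow p/(p-2)$ exhausts the range \eqref{soglia}. Other powers of the gradient can be treated at no extra cost. For $0<s<1$ we set
\[
V_s(z)=|z|^{\frac{p-1}{1+s}-1}\,z,\qquad z\in\R^N,
\]
so that $\V=V_{(p-2)/p}(\nabla U)$.

\begin{teo}
\label{teo:general}
Let $p>2$, $0<s<1$ and $r\ge 1$ be such that
\begin{equation}
\label{range}
q:=(1+s)\,r<1+\min\left\{\frac{1}{s},\,\frac{p}{p-2}\right\}.
\end{equation}
If $U\in W^{1,p}_\loc(\Omega)$ is a local weak solution of \eqref{plap} with $f\in F^{s}_{r,\infty,\loc}(\Omega)$, then $V_s(\nabla U)\in W^{1,q}_\loc(\Omega;\R^N)$. Estimate \eqref{stima} holds with $V_s(\nabla U)$ in place of $\V$ and with $C=C(N,p,s,r)>0$.
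\end{teo}

For instance, when $2<p<3$ we may take $s=p-2$. We then get $U\in W^{2,(p-1)\,r}_\loc$ for $f\in F^{p-2}_{r,\infty,\loc}$ and $1\le r<1/(p-2)$.

\begin{oss}[Sharpness]
\label{oss:sharp}
The examples of Section \ref{sec:5} show the following about Theorem \ref{teo:main}, in every dimension.
\begin{itemize}
\item The conclusion is false for $r=p/(p-2)$, even if $f$ is constant.
\item For a given $r$, the exponent $q$ cannot be increased.
\item The order $s$ cannot be lowered, even among H\"older continuous data.
\item $F^s_{r,\infty}$ cannot be replaced by a Besov space $B^s_{r,d}$ with $d>r$. All the other Besov and Triebel-Lizorkin spaces with parameters $s$ and $r$ are contained in $F^s_{r,\infty}$.
\end{itemize}
The same holds for Theorem \ref{teo:general} when $s\ge (p-2)/p$, in which case \eqref{range} reads $r<1/s$. For $s<(p-2)/p$ we do not claim that \eqref{range} is optimal. By Morrey's embedding, the range $r<1/s$ for all small $s$ would make the gradient of every $p-$harmonic function H\"older continuous with any exponent below $1/(p-1)$. This is closely tied to the open $C^{p'}$ conjecture.
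\end{oss}

\begin{oss}[Comparison with other results]
For $q=2$, the assumption of \cite{BS} was weakened to $f\in B^{(p-2)/p}_{p',1}$, see \cite{IK, AGP}. The best result known to us is due to Kim \cite{Kim}: the condition $f\in B^{(p-2)/p}_{b,d,\loc}$ guarantees $\V\in W^{1,2}_\loc$ if and only if $b\ge p'$ and $d\le b$. That paper also treats other powers of the gradient, systems and boundary estimates, and it contains a higher integrability statement for H\"older data. Kim's admissible spaces are all locally contained in $F^{(p-2)/p}_{p',\infty}$. Hence, for the scalar interior problem, Theorem \ref{teo:main} is stronger already when $q=2$. It covers for example the Bessel potential space $H^{(p-2)/p,p'}$, which lies in none of them.

The main novelty is the range of $q$. Even for constant $f$, we know of no earlier result which reaches \eqref{soglia} for general $N$ and $p$. In that special case the range would follow from the $C^{p'}$ conjecture and the weighted estimates of \cite{DS}. The conjecture is known in the plane \cite{ATU}, for $p$ near $2$ \cite{LL} and for $p$ large \cite{MWZ1}, and is otherwise open, see \cite{MWZ2}. We make no use of it.

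The flux $|\nabla U|^{p-2}\,\nabla U$ corresponds formally to $s=0$. It is in $W^{1,2}_\loc$ for $f\in L^2_\loc$, by Cianchi and Maz'ya \cite{CM}. De Filippis, Kuusi and Mingione \cite{DKM} extended this to the exponents $1<q<2+\sigma_0$, where $\sigma_0>0$ comes from Gehring's lemma. Fractional estimates for the flux in the plane are in \cite{BDW}. In one dimension our problem amounts to differentiating a root of a given function, a question studied by Ghisi and Gobbino \cite{GG}.
\end{oss}

\subsection{About the proof}
For a vector field $X$, let $\D X$ collect its divergence and its curl. If $U$ is $p-$harmonic, a formal computation gives
\begin{equation}
\label{beltrami}
|\D\V|=\frac{p-2}{p}\,\big|\nabla |\V|\big|\le \frac{p-2}{p}\,|\nabla \V|.
\end{equation}
On the other hand, compactly supported fields satisfy
\begin{equation}
\label{divcurl0}
\|\nabla X\|_{L^q}\le (q-1)\,\|\D X\|_{L^q},\qquad q\ge 2,
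\end{equation}
in every dimension, see Theorem \ref{teo:divcurl}. After a localization, the right-hand side of \eqref{beltrami} can thus be absorbed as long as
\[
(q-1)\,\frac{p-2}{p}<1,
\]
and this is exactly \eqref{soglia}. Absorption arguments of this kind are classical for Beltrami systems \cite{IM}, and were used for the $p-$Laplacian with $p$ near $2$ in \cite{MRS}. The precise constant in \eqref{divcurl0} is what allows us to treat every $p$. A constant right-hand side produces one more term, of size $|f|\,|\nabla U|^{(2-p)/2}$. By an estimate of Damascelli and Sciunzi \cite{DS}, it belongs to $L^q$ in the same range.

For a general $f$ we compare $U$, on every ball, with the solution having a constant right-hand side. Let $A=|\nabla U|^{p-2}\,\nabla U$. Where $A$ is close to a nonzero vector and $f$ oscillates little, a pointwise Schauder estimate controls all the smaller scales. On the other cubes $Q$, of side $\ell$, the relevant quantity is
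\[
\left(\ell^{-1-s}\fint_Q |A|\,dx\right)^r|Q|.
\]
We show that its sum is halved from one generation of cubes to the next, up to an error coming from the cubes where $f$ oscillates much. On those cubes $|A|\lesssim \ell^{1+s}\,f^\sharp_{s}$ pointwise. At each point the errors therefore form a {\it geometric} series, dominated by $(f^\sharp_s)^r$. This is why no summability over the scales is required of $f$.

\begin{oss}[The origin of \eqref{divcurl0}]
The proof of \eqref{divcurl0} joins two existing ideas. The first is to replace the Calder\'on-Zygmund decomposition by an obstacle problem, as done by Ouyang, Spector and Stockdale \cite{OSS} for the Riesz transform and in \cite{DKM} for nonlinear equations. The second is the representation of Burkholder's function \cite{Bu} as an integral of a piecewise quadratic one, see \cite{BMS}. For $N=2$ the argument also gives the bound on the Beurling transform conjectured by Iwaniec \cite{Iw}. We claim no priority for this linear inequality. Since we have no published proof to refer to, we give a complete one.
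\end{oss}

\subsection{Plan of the paper}
Section \ref{sec:2} contains the notation, the function spaces and the statement of \eqref{divcurl0}. In Section \ref{sec:3} we study the equation with a constant right-hand side and compare it with \eqref{plap}. The two theorems are proved in Section \ref{sec:4}, and their optimality in Section \ref{sec:5}. Appendix \ref{sec:A} is devoted to \eqref{divcurl0}.

\section{Preliminaries}
\label{sec:2}

\subsection{Notation}
We write $\psi_B$ for the average of $\psi$ on a ball $B$, and $\lambda B$ for the concentric ball dilated by $\lambda$. Matrices carry the Hilbert-Schmidt norm. We set
\[
\A(z)=|z|^{p-2}\,z,\qquad \mbox{ so that }\qquad \A(z)=|V_s(z)|^s\,V_s(z)\quad \mbox{ and }\quad |\A(z)|=|V_s(z)|^{1+s}.
\]
We use the elementary inequalities
\begin{equation}
\label{potenze}
\big||z|^{\beta-1}z-|w|^{\beta-1}w\big|\simeq (|z|+|w|)^{\beta-1}\,|z-w|,\qquad \beta>0,
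\end{equation}
\begin{equation}
\label{monotona}
\langle \A(z)-\A(w),z-w\rangle\simeq (|z|+|w|)^{p-2}\,|z-w|^2,
\end{equation}
with constants depending on $\beta$ and on $p$, respectively.

Given $f\in L^1_\loc(\Omega)$, a local weak solution of \eqref{plap} is a function $U\in W^{1,p}_\loc(\Omega)$ such that $\int\langle\A(\nabla U),\nabla\varphi\rangle\,dx=\int f\,\varphi\,dx$ for all $\varphi\in C^\infty_0(\Omega)$. By approximation, every $\varphi\in W^{1,p}_0(B)\cap L^\infty(B)$ with $B\Subset\Omega$ is then admissible. For $\rho,M>0$, the function
\begin{equation}
\label{scala}
y\mapsto \frac{U(x_0+\rho\,y)}{\rho\,M^{1/(p-1)}}\qquad \mbox{ solves \eqref{plap} with datum }\qquad y\mapsto\frac{\rho}{M}\,f(x_0+\rho\,y),
\end{equation}
and its flux is that of $U$ divided by $M$.

\subsection{Functional spaces}
Let $0<s<1$ and $1\le r<\infty$. For a ball $B$ of radius $\rho$ we set
\[
\omega(B)=\rho^{-s}\fint_B|f-f_B|\,dx,
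\]
and for a ball $B_0$ and $x\in B_0$
\[
f^\sharp_{s,B_0}(x)=\sup\big\{\omega(B)\,:\, x\in B\subset B_0\big\}.
\]
We say that $f\in F^s_{r,\infty,\loc}(\Omega)$ if $f\in L^1_\loc(\Omega)$ and $f^\sharp_{s,B_0}\in L^r(B_0)$ for every ball $B_0\Subset\Omega$. This is the local version of the space of \cite{DeS}, which coincides with the Triebel-Lizorkin space $F^s_{r,\infty}$ by \cite{Se}. Only the definition is used in the proofs. For $x\in B\subset B_0$ we have
\[
\omega(B)^r\le 2^r\,\rho^{-s\,r}\fint_B|f(y)-f(x)|^r\,dy\le C\int_{B_0}\frac{|f(y)-f(x)|^r}{|x-y|^{N+s\,r}}\,dy.
\]
Thus $\|f^\sharp_{s,B_0}\|_{L^r(B_0)}\le C\,[f]_{W^{s,r}(B_0)}$, where $[\,\cdot\,]_{W^{s,r}}$ is the Gagliardo seminorm.

\subsection{Gradient bounds}
We need the classical $C^{1,\alpha}$ estimate, in the following form.
\begin{teo}
\label{teo:c1a}
There exist $\alpha\in(0,1)$ and $C>0$, depending only on $N$ and $p$, with the following property. If $v\in W^{1,p}(B_1)$ solves $-\Delta_p v=\kappa$ with $\kappa\in\R$, and $\fint_{B_1}|\nabla v|^{p-1}\,dx\le M$, then
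\[
|\kappa|\le C\,M\qquad \mbox{ and }\qquad \|\nabla v\|_{C^{0,\alpha}(B_{7/8})}\le C\,M^\frac{1}{p-1}.
\]
\end{teo}
The bound on $\kappa$ follows by testing with a cut-off function. The sup bound on $\nabla v$ is contained in \cite[Theorem 1.1]{KM}, and the H\"older bound in \cite{Di, To}. We will combine it with the interpolation inequality
\begin{equation}
\label{interp}
[\psi]_{C^{0,\alpha}(B_{7/8})}\le L,\quad \|\psi\|_{L^1(B_{7/8})}\le\mu\le 1\quad \Longrightarrow\quad \sup_{B_{3/4}}|\psi|\le C\,(1+L)\,\mu^\frac{\alpha}{N+\alpha}.
\end{equation}

\subsection{An inequality for divergence and curl}
For a vector field $X$ on $\R^N$ we set
\[
\D X=\Big(\dive X,\ (\partial_i X_j-\partial_j X_i)_{i<j}\Big)\in\R^{1+N(N-1)/2},
\]
and we measure it with the Euclidean norm. The next result is proved in Appendix \ref{sec:A}.
\begin{teo}
\label{teo:divcurl}
For every $2\le q<\infty$ and every $X\in C^\infty_0(\R^N;\R^N)$ we have
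\[
\|\nabla X\|_{L^q(\R^N)}\le (q-1)\,\|\D X\|_{L^q(\R^N)}.
\]
\end{teo}

\section{Estimates for a frozen problem}
\label{sec:3}

We begin with the case of a constant right-hand side. The upper bound on $q$ enters the proof only here.

\begin{prop}[Sobolev estimate]
\label{prop:frozen}
Let $(p-2)/p\le\sigma<1$ and $2\le q<1+1/\sigma$. Let $v$ be as in Theorem \ref{teo:c1a}. Then $V_\sigma(\nabla v)\in W^{1,q}(B_{1/2};\R^N)$ and
\[
\int_{B_{1/2}}|\nabla V_\sigma(\nabla v)|^q\,dx\le C(N,p,\sigma,q,M).
\]
\end{prop}
\begin{proof}
For $0<\eps\le 1$, let $v^\eps\in v+W^{1,p}_0(B_{7/8})$ solve
\[
-\dive\big(h^{p-2}\,\nabla v^\eps\big)=\kappa,\qquad \mbox{ where } h=(\eps+|\nabla v^\eps|^2)^\frac{1}{2}.
\]
By Theorem \ref{teo:c1a} and minimality, $\|\nabla v^\eps\|_{L^p(B_{7/8})}\le C$. It is classical (see \cite{Di, To}) that $v^\eps$ is smooth, that $\nabla v^\eps\to\nabla v$ in $L^p(B_{7/8})$, and that $h\le C$ on $B_{3/4}$ uniformly in $\eps$. We set
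\[
e=\frac{\nabla v^\eps}{h},\qquad \mathbb{B}=h^{p-2}\,\big(\mathrm{Id}+(p-2)\,e\otimes e\big).
\]
Then $|e|\le 1$ and $\nabla h=D^2v^\eps\,e$, and the equation reads
\begin{equation}
\label{nondiv}
\mathrm{tr}(\mathbb{B}\,D^2v^\eps)=h^{p-2}\,\big(\Delta v^\eps+(p-2)\,\langle e,\nabla h\rangle\big)=-\kappa.
\end{equation}

\smallskip\noindent
{\it Step 1: negative powers of $h$.} We follow \cite{DS}. Let $\Sigma=\sum_j\langle\mathbb{B}\,\nabla v^\eps_{x_j},\nabla v^\eps_{x_j}\rangle$. Since $\nabla h=\sum_j e_j\,\nabla v^\eps_{x_j}$, we have $\langle\mathbb{B}\,\nabla h,\nabla h\rangle\le\Sigma$. Take $0\le\tau<1$ and $\zeta\in C^\infty_0(B_{3/4})$. We test the equation $\dive(\mathbb{B}\,\nabla v^\eps_{x_j})=0$ with $\zeta^2\,h^{-\tau}\,v^\eps_{x_j}$ and sum over $j$. This gives
\[
\int\zeta^2\,h^{-\tau}\,\big(\Sigma-\tau\,\langle\mathbb{B}\,\nabla h,\nabla h\rangle\big)\,dx=-2\int\zeta\,h^{1-\tau}\,\langle\mathbb{B}\,\nabla h,\nabla\zeta\rangle\,dx.
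\]
By the Cauchy-Schwarz inequality,
\[
\int\zeta^2\,h^{-\tau}\,\Sigma\,dx\le\frac{4\,(p-1)}{(1-\tau)^2}\int h^{p-\tau}\,|\nabla\zeta|^2\,dx.
\]
Moreover, $\kappa^2\le C\,h^{p-2}\,\Sigma$ by \eqref{nondiv}. As $h\le C$, we conclude that
\begin{equation}
\label{negative}
\int_{B_{5/8}}\kappa^2\,h^{-\beta}\,dx\le C(N,p,\beta,M),\qquad \mbox{ for every } 0\le\beta<p-1.
\end{equation}

\smallskip\noindent
{\it Step 2: a pointwise inequality.} Let $a=(p-1)/(1+\sigma)$ and $X=h^{a-1}\,\nabla v^\eps$. We have $p-1-a=\sigma\,a$, and the assumption $\sigma\ge(p-2)/p$ gives
\begin{equation}
\label{asigma}
|a-1|\le\sigma\,a.
\end{equation}
From $\partial_jX_i=h^{a-1}\,\big(v^\eps_{x_ix_j}+(a-1)\,e_i\,h_{x_j}\big)$ and \eqref{nondiv} we get
\[
\dive X=-\sigma\,a\,h^{a-1}\,\langle e,\nabla h\rangle-\kappa\,h^{-\sigma a},\qquad \partial_iX_j-\partial_jX_i=(a-1)\,h^{a-1}\,(e_j\,h_{x_i}-e_i\,h_{x_j}).
\]
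By \eqref{asigma} and Lagrange's identity,
\[
|\D X|\le\sigma\,a\,h^{a-1}\,|e|\,|\nabla h|+|\kappa|\,h^{-\sigma a}.
\]
On the other hand,
\[
\sum_i e_i\,\nabla X_i=h^{a-1}\,\big(1+(a-1)\,|e|^2\big)\,\nabla h\qquad \mbox{ and }\qquad 1+(a-1)\,|e|^2\ge a\,|e|^2.
\]
Hence $|\nabla X|\ge a\,h^{a-1}\,|e|\,|\nabla h|$, and we arrive at
\begin{equation}
\label{chiave}
|\D X|\le\sigma\,|\nabla X|+|\kappa|\,h^{-\sigma a}.
\end{equation}

\smallskip\noindent
{\it Step 3: absorption.} Let $\zeta\in C^\infty_0(B_{5/8})$ satisfy $0\le\zeta\le1$ and $\zeta\equiv 1$ on $B_{1/2}$. Since $X$ is uniformly bounded on $B_{3/4}$, Theorem \ref{teo:divcurl} and \eqref{chiave} yield
\[
\|\nabla(\zeta X)\|_{L^q}\le\sigma\,(q-1)\,\|\nabla(\zeta X)\|_{L^q}+C+C\,\|\kappa\,h^{-\sigma a}\|_{L^q(B_{5/8})}.
\]
The assumption $q<1+1/\sigma$ is equivalent both to $\sigma\,(q-1)<1$ and to $\sigma\,a\,q<p-1$. Thus the first term on the right can be absorbed. The last one is bounded by \eqref{negative}, because $|\kappa|^q\le C\,\kappa^2$. Finally, $X\to V_\sigma(\nabla v)$ almost everywhere along a sequence $\eps\to0$, and we conclude by weak compactness.
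\end{proof}

We now compare a solution with the solution of the frozen problem. The method is that of \cite{BG}, and \eqref{comp2} is a variant of the linearized estimates of \cite{KM}.

\begin{lemma}[Comparison]
\label{lm:comp}
Let $u\in W^{1,p}(B_1)$ solve $-\Delta_pu=f$ with $f\in L^1(B_1)$. For $\kappa\in\R$, let $v\in u+W^{1,p}_0(B_1)$ solve $-\Delta_pv=\kappa$, and set $\mu=\|f-\kappa\|_{L^1(B_1)}$. Then, with $C=C(N,p)$,
\begin{equation}
\label{comp1}
\int_{B_1}|\nabla u-\nabla v|^{p-1}\,dx\le C\,\mu,
\end{equation}
\begin{equation}
\label{comp2}
\int_{B_1}|\nabla u-\nabla v|\,dx\le C\,\mu+C\,\big|\{x\in B_1\,:\,|\nabla u|<1/2\}\big|.
\end{equation}
\end{lemma}
\begin{proof}
Let $w=u-v$, which we may assume to be nonzero, and let $\chi=N/(N-1)$. For $d>0$ we test the difference of the equations with $\int_0^w(d+|t|)^{-\chi}\,dt$, which is bounded by $C\,d^{1-\chi}$. By \eqref{monotona},
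\begin{equation}
\label{tronca}
\int_{B_1}\frac{(|\nabla u|+|\nabla v|)^{p-2}\,|\nabla w|^2}{(d+|w|)^\chi}\,dx\le C\,d^{1-\chi}\,\mu.
\end{equation}
First take $d=\|\nabla w\|_{L^{p-1}}$. Sobolev's inequality gives $\|w\|_{L^{\chi(p-1)}}\le C\,d$, so that
\[
d^{p-1}\le\left(\int_{B_1}\frac{|\nabla w|^p}{(d+|w|)^\chi}\,dx\right)^\frac{p-1}{p}\left(\int_{B_1}(d+|w|)^{\chi(p-1)}\,dx\right)^\frac{1}{p}\le C\,(d\,\mu)^\frac{p-1}{p}.
\]
This is \eqref{comp1}. Next take $d=\|\nabla w\|_{L^1}$, so that $\|w\|_{L^\chi}\le C\,d$, and let $E$ be the set in \eqref{comp2}. On $E$ we use $|\nabla w|\le 1+|\nabla w|^{p-1}$ and \eqref{comp1}. Outside $E$ we use \eqref{tronca} and the Cauchy-Schwarz inequality. We obtain $d\le|E|+C\,\mu+C\,(d\,\mu)^{1/2}$, and \eqref{comp2} follows.
\end{proof}

The last ingredient is a pointwise Schauder estimate, obtained by successive comparisons as in \cite{Wa}. The balls are centered at the origin.

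\begin{prop}[Nondegenerate points]
\label{prop:schauder}
Let $0<s<1$. There exist $\eps_0\in(0,1)$ and $C>0$, depending only on $N,p$ and $s$, with the following property. Let $u\in W^{1,p}(B_1)$ solve $-\Delta_pu=f$ with $f\in L^1(B_1)$, and suppose that for a unit vector $z$
\[
\fint_{B_1}|\A(\nabla u)-z|\,dx\le\eps_0\qquad \mbox{ and }\qquad \sup_{0<t\le1}\omega(B_t)\le\eps_0.
\]
Then for every $0<t\le1$
\[
\fint_{B_t}|\A(\nabla u)|\,dx\le C\qquad \mbox{ and }\qquad \inf_{\xi\in\R^N}\fint_{B_t}|V_s(\nabla u)-\xi|\,dx\le C\,t.
\]
\end{prop}
\begin{proof}
By summing over dyadic radii, we see that $\kappa=\lim_{t\to0}f_{B_t}$ exists and that $\fint_{B_t}|f-\kappa|\,dx\le C\,\eps_0\,t^s$. We set
\[
t_j=4^{-j},\qquad B^j=B_{t_j},\qquad \mu_j=\eps_0\,t_j^{1+s},
\]
and let $v_j\in u+W^{1,p}_0(B^j)$ solve $-\Delta_pv_j=\kappa$. All the results quoted below are applied after the rescaling \eqref{scala} with $M=1$. By \eqref{comp1},
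\begin{equation}
\label{s1}
\fint_{B^j}|\nabla u-\nabla v_j|^{p-1}\,dx\le C\,\mu_j.
\end{equation}
We claim that for $\eps_0$ small and every $j\ge0$
\begin{equation}
\label{s2}
\sup_{\frac34B^j}|\nabla v_j-z|\le\frac14\qquad \mbox{ and }\qquad \fint_{B^j}|\nabla u-\nabla v_j|\,dx\le C\,\mu_j.
\end{equation}
Since $\A(z)=z$, \eqref{potenze} gives $\fint_{B_1}|\nabla u-z|^{p-1}\,dx\le C\,\eps_0$. Thus the second estimate for $j=0$ follows from \eqref{comp2}. By \eqref{s1}, Theorem \ref{teo:c1a} and \eqref{interp}, we also have $|\nabla v_0-z|\le1/8$ on $B_{3/4}$ if $\eps_0$ is small.

Suppose that \eqref{s2} holds up to the index $j$. At the points of $B^{j+1}$ where $|\nabla u|<1/2$ we have $|\nabla u-\nabla v_j|\ge1/4$. By \eqref{s1}, these points have measure at most $C\,\mu_j\,|B^{j+1}|$. Then \eqref{comp2} gives the second estimate for $j+1$, with a constant independent of $j$. In particular,
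\begin{equation}
\label{s3}
\fint_{B^{j+1}}|\nabla v_{j+1}-\nabla v_j|\,dx\le C\,\mu_j.
\end{equation}
By \eqref{s1} and the bound on $\nabla v_j$, we have $\fint_{B^{j+1}}|\nabla v_{j+1}|^{p-1}\,dx\le C$. Theorem \ref{teo:c1a} thus applies to both $v_j$ and $v_{j+1}$ on $B^{j+1}$, and \eqref{interp} gives
\[
\sup_{\frac34B^{j+1}}|\nabla v_{j+1}-\nabla v_j|\le C\,\mu_j^\frac{\alpha}{N+\alpha}.
\]
If $\eps_0$ is small, the sum over $j$ of the right-hand sides is at most $1/8$. This proves \eqref{s2} for $j+1$.

On $\frac34B^{j+1}$, both $\nabla v_j$ and $\nabla v_{j+1}$ take values in the ball of center $z$ and radius $1/4$, where $\A$ is smooth and uniformly elliptic. By the Schauder theory \cite{GT}, the rescaled gradients are uniformly bounded in $C^2$ on the set corresponding to $\frac58B^{j+1}$. The difference $v_{j+1}-v_j$ solves the homogeneous linear equation in divergence form with matrix
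\[
\int_0^1D\A\big((1-\lambda)\,\nabla v_j+\lambda\,\nabla v_{j+1}\big)\,d\lambda.
\]
The interior estimates for this equation and \eqref{s3} give
\[
\sup_{\frac12B^{j+1}}|D^2v_{j+1}-D^2v_j|\le C\,\frac{\mu_j}{t_j}\le C\,t_j^s.
\]
Similarly $|D^2v_0|\le C$ on $B_{1/2}$. By summation, $|D^2v_j|\le C$ on $\frac12B^j$ for all $j$.

The conclusion is obvious for $t>1/2$. If $t_{j+1}/2<t\le t_j/2$, we set $z_j=\nabla v_j(0)$, so that $3/4\le|z_j|\le5/4$. By \eqref{s1}, \eqref{s2} and the bound on $D^2v_j$,
\[
\fint_{B_t}\big(|\nabla u-z_j|+|\nabla u-z_j|^{p-1}\big)\,dx\le C\,t.
\]
This gives the first assertion. It gives the second as well, since by \eqref{potenze} the integrand dominates a multiple of $|V_s(\nabla u)-V_s(z_j)|$.
\end{proof}

\section{Proof of Theorems \ref{teo:main} and \ref{teo:general}}
\label{sec:4}

Let $s,r,q,U$ and $f$ be as in Theorem \ref{teo:general}. In this section all constants depend only on $N,p,s$ and $r$. We write
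\[
A=\A(\nabla U),\qquad W=V_s(\nabla U),\qquad \theta=\frac{1}{1+s},
\]
so that $|W|=|A|^\theta$ and $\theta\,q=r$.

To a half-open cube $Q$ of side $\ell$ we associate the concentric ball $B_Q$ of radius $2\sqrt N\,\ell$. Thus $Q$ lies in the closure of $\frac14B_Q$. Given an odd integer $m\ge5$, the {\it children} of $Q$ are the $m^N$ cubes of side $\ell/m$ into which it splits. For each child $Q'$ we have $B_{Q'}\subset\frac12B_Q$. The balls associated with the cubes of a grid have overlap bounded in terms of $N$ only.

We fix a cube $Q_0$ with $B_0:=B_{Q_0}\Subset\Omega$, and we set $g=f^\sharp_{s,B_0}$. For a ball $B\subset B_0$ of radius $\rho$, let
\[
\Phi(B)=\rho^{-1-s}\fint_B|A|\,dx.
\]
Given $\eps_1,\delta>0$, we say that $B$ is {\it flat} if
\[
\fint_B|A-A_B|\,dx<\eps_1\fint_B|A|\,dx,
\]
and {\it degenerate} otherwise. We say that $B$ is {\it forced} if $\omega(B)>\delta\,\Phi(B)$. We use the same words for a cube $Q$ when they apply to $B_Q$, and we write $\Phi(Q)=\Phi(B_Q)$. The parameters $\eps_1$, $m$ and $\delta$ are chosen in Lemma \ref{lm:step}, subject to
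\[
\eps_1\le2^{-N-1}\,\eps_0\q\quad \mbox{ and }\qquad \delta\le\eps_0,
\]
where $\eps_0$ is given by Proposition \ref{prop:schauder}.

\begin{lemma}
\label{lm:flat}
Let $B\subset B_0$ be a flat ball of radius $\rho$, and let $x\in\frac12B$ satisfy $g(x)\le\delta\,\Phi(B)$. Then for every $0<t\le\rho/2$
\[
\fint_{B_t(x)}|A|\,dy\le C\fint_B|A|\,dy\qquad \mbox{ and }\qquad \inf_{\xi\in\R^N}\fint_{B_t(x)}|W-\xi|\,dy\le C\,t\,\Phi(B)^\theta.
\]
\end{lemma}
\begin{proof}
Flatness gives $\frac12\fint_B|A|\,dy\le|A_B|\le\fint_B|A|\,dy$. It follows that
\[
\fint_{B_{\rho/2}(x)}|A-A_B|\,dy\le\eps_0\,|A_B|\qquad \mbox{ and }\qquad \left(\frac\rho2\right)^{1+s}g(x)\le\eps_0\,|A_B|.
\]
We rescale $B_{\rho/2}(x)$ to $B_1$ by \eqref{scala} with $M=|A_B|$, and apply Proposition \ref{prop:schauder}.
\end{proof}

\begin{lemma}[One generation]
\label{lm:step}
The parameters $\eps_1,m,\delta$ can be chosen so that the following holds for every cube $Q$ which is not forced and satisfies $B_Q\subset B_0$.
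\begin{itemize}
\item[(a)] If $Q$ is flat, then all its children are flat.
\item[(b)] Every degenerate child $Q'$ satisfies $\fint_{B_{Q'}}|A|\,dx\le\fint_{B_Q}|A|\,dx$.
\item[(c)] The sum of $\Phi(Q')^r\,|Q'|$ over the degenerate children is at most $\frac12\,\Phi(Q)^r\,|Q|$.
\end{itemize}
\end{lemma}
\begin{proof}
There is nothing to prove if $\Phi(Q)=0$. Otherwise, by \eqref{scala} we may assume that
\[
B_Q=B_1,\qquad \fint_{B_1}|A|\,dx=1,\qquad \fint_{B_1}|f-f_{B_1}|\,dx\le\delta.
\]
We choose $\eps_1$ first, then $m$, then $\delta$. In this proof the constants $C$ do not depend on $m$ or $\delta$.

Let $v$ be the function of Lemma \ref{lm:comp} with $\kappa=f_{B_1}$, and set $A^v=\A(\nabla v)$. By \eqref{comp1} and Theorem \ref{teo:c1a}, we have $\|A^v\|_{C^{0,\alpha}(B_{7/8})}\le C(N,p)$. By \eqref{potenze}, \eqref{comp1} and H\"older's inequality,
\[
\fint_{B_1}|A-A^v|\,dx\le C\,\delta^\frac{1}{p-1}.
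\]
Once $m$ is fixed, we take $\delta$ so small that the right-hand side is at most $m^{-N-3}$. The ball $B'$ of a child has radius $1/m$, hence
\begin{equation}
\label{figlio}
\fint_{B'}|A-A^v|\,dx\le m^{-3},\qquad \fint_{B'}|A-A_{B'}|\,dx\le\fint_{B'}|A^v-A^v_{B'}|\,dx+2\,m^{-3}\le C\,m^{-\alpha}.
\end{equation}

(a) Let $Q$ be flat and $m^{-N-3}\le\eps_1$. Then $|A_{B_1}|\ge1-\eps_1$ and $\fint_{B_1}|A^v-A_{B_1}|\,dx\le2\,\eps_1$. By \eqref{interp}, we can fix $\eps_1$ so small that $|A^v|\ge1/2$ on $B_{1/2}$. Then $\fint_{B'}|A|\,dx\ge1/4$, and \eqref{figlio} shows that $B'$ is flat if $m$ is large.

(b) If $B'$ is degenerate, \eqref{figlio} gives $\fint_{B'}|A|\,dx\le C\,m^{-\alpha}$, which is at most $1$ for $m$ large. By the H\"older continuity of $A^v$, we also get
\begin{equation}
\label{piccolo}
\sup_{B'}|A^v|\le C\,m^{-\alpha}.
\end{equation}

(c) By \eqref{range}, we can choose $\sigma$ with
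\[
\max\left\{s,\frac{p-2}{p}\right\}<\sigma<1\qquad \mbox{ and }\qquad q<1+\frac1\sigma.
\]
Let $X=V_\sigma(\nabla v)$. Proposition \ref{prop:frozen}, applied with the exponent $\max\{q,2\}$, gives
\begin{equation}
\label{usofrozen}
\int_{B_{1/2}}|\nabla X|^q\,dx\le C.
\end{equation}
Let $B'$ be degenerate. Since $A^v=|X|^\sigma X$, the chain rule and \eqref{piccolo} show that on $B'$
\[
|\nabla A^v|\le C\,|A^v|^\frac{\sigma}{1+\sigma}\,|\nabla X|\le C\,m^{-\tau}\,|A^v|^\frac{s}{1+s}\,|\nabla X|,\qquad \tau=\alpha\left(\frac{\sigma}{1+\sigma}-\frac{s}{1+s}\right)\in(0,1).
\]
We now use the degeneracy of $B'$, \eqref{figlio}, Poincar\'e's inequality and Young's inequality:
\[
\begin{split}
\eps_1\fint_{B'}|A|\,dx&\le C\,m^{-1-\tau}\fint_{B'}|A^v|^\frac{s}{1+s}\,|\nabla X|\,dx+2\,m^{-3}\\
&\le\frac{\eps_1}{2}\fint_{B'}|A|\,dx+C\,m^{-(1+\tau)(1+s)}\fint_{B'}|\nabla X|^{1+s}\,dx+3\,m^{-3}.
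\end{split}
\]
We absorb the first term and multiply by $m^{1+s}$. By Jensen's inequality,
\[
\Phi(B')^r\le C\,m^{-\tau\,r}\fint_{B'}\big(1+|\nabla X|^q\big)\,dx.
\]
The balls $B'$ lie in $B_{1/2}$ and have bounded overlap. Hence, by \eqref{usofrozen}, the sum in (c) is at most $C\,m^{-\tau\,r}$. As $\Phi(Q)=1$ and $|Q|$ depends only on $N$, it suffices to take $m$ large.
\end{proof}

From now on $\eps_1,m$ and $\delta$ are fixed. The next lemma could also be derived from the potential estimate of \cite{KM}.

\begin{lemma}
\label{lm:point}
Let $B\subset B_0$ be a ball of radius $\rho$. For almost every $x\in\frac12B$ we have
\[
|A(x)|\le C\,\rho^{1+s}\,\big(\Phi(B)+g(x)\big).
\]
In particular, if $B$ is forced, then $|A|\le C\,\rho^{1+s}\,g$ almost everywhere in $\frac12B$.
\end{lemma}
\begin{proof}
Let $x$ be a Lebesgue point of $A$ with $g(x)<\infty$. Let $B^j$ be the ball of center $x$ and radius $m^{-j}\rho/2$. Since $m$ is odd, these are the balls of a sequence of cubes, each one a child of the previous. We set
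\[
M_j=\fint_{B^j}|A|\,dy,\qquad \Lambda=M_0+\frac{\rho^{1+s}\,g(x)}{\delta},
\]
and we prove that $|A(x)|\le C\,\Lambda$. This is clear if $M_j\le m^N\Lambda$ for every $j$. Otherwise, let $j\ge1$ be the first index with $M_j>m^N\Lambda$. Since $M_j\le m^NM_{j-1}$, we have
\[
\Lambda<M_{j-1}<M_j\le m^{2N}\Lambda.
\]
Thus $\omega(B^i)\le g(x)\le\delta\,\Phi(B^i)$ for $i=j-1$ and $i=j$. In particular $B^{j-1}$ is not forced, and Lemma \ref{lm:step}(b) shows that $B^j$ is flat. Lemma \ref{lm:flat} then gives $|A(x)|\le C\,M_j\le C\,\Lambda$.

If $B$ is forced, then $\Phi(B)\le g/\delta$ in $B$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:general}]
Let $\mathcal{Q}_j$ be the $j-$th generation of descendants of $Q_0$, and let $\rho_j=m^{-j}\rho_0$ be the radius of the associated balls. All these balls lie in $B_0$.

\smallskip\noindent
{\it Step 1: summing over the degenerate cubes.} We set
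\[
S_j=\sum_{Q\in\mathcal{Q}_j\ \text{degenerate}}\Phi(Q)^r\,|Q|,\qquad F_j=\sum_{Q\in\mathcal{Q}_j\ \text{forced}}\ \ \sum_{Q'\ \text{child of}\ Q}\Phi(Q')^r\,|Q'|.
\]
By Lemma \ref{lm:step}(a), the parent of a degenerate cube is forced or degenerate. Hence Lemma \ref{lm:step}(c) gives
\begin{equation}
\label{ricorsione}
S_{j+1}\le\frac12\,S_j+F_j.
\end{equation}
By Jensen's inequality, the bounded overlap of the balls and Lemma \ref{lm:point},
\[
F_j\le C\sum_{Q\in\mathcal{Q}_j\ \text{forced}}\int_{\frac12B_Q}\left(\frac{|A|}{\rho_j^{1+s}}\right)^rdx\le C\int_{B_0}\left(\frac{|A|}{\rho_j^{1+s}}\right)^r1_{\{|A|\le C\,\rho_j^{1+s}\,g\}}\,dx.
\]
For a fixed $x$, the nonzero values of the last integrand form a geometric progression in $j$, whose terms do not exceed $(C\,g(x))^r$. Therefore $\sum_jF_j\le C\int_{B_0}g^r\,dx$. Each $S_j$ is finite, so \eqref{ricorsione} yields
\begin{equation}
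\label{somma}
\sum_{j\ge0}S_j\le2\,\Phi(Q_0)^r\,|Q_0|+C\int_{B_0}g^r\,dx.
\end{equation}

\smallskip\noindent
{\it Step 2: a pointwise bound for the oscillation of $W$.} For $x\in Q_0$, let $Q_j\in\mathcal{Q}_j$ be the cube containing $x$. We define
\[
H(x)=\Phi(Q_0)+\frac{g(x)}{\delta}+\sup\big\{\Phi(Q_j)\,:\,Q_j\mbox{ is degenerate}\big\},
\]
where the supremum of the empty set is $0$. By \eqref{somma},
\begin{equation}
\label{Hr}
\int_{Q_0}H^r\,dx\le C\,\Phi(Q_0)^r\,|Q_0|+C\int_{B_0}g^r\,dx.
\end{equation}
We claim that
\begin{equation}
\label{oscW}
\inf_{\xi\in\R^N}\fint_{B_t(x)}|W-\xi|\,dy\le C\,t\,H(x)^\theta,\qquad \mbox{ for } 0<t\le\frac{\rho_0}{2}.
\end{equation}
Let $k\in\{1,2,\dots,\infty\}$ be the first index with $\Phi(Q_k)>H(x)$. If $j<k$ and $\rho_{j+1}/2<t\le\rho_j/2$, then $B_t(x)\subset B_{Q_j}$ and
\[
\fint_{B_t(x)}|W|\,dy\le\left(\fint_{B_t(x)}|A|\,dy\right)^\theta\le C\,\rho_j\,\Phi(Q_j)^\theta\le C\,t\,H(x)^\theta.
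\]
This proves \eqref{oscW} if $k=\infty$. If $k$ is finite, the definition of $H$ shows that $Q_k$ is flat and that $g(x)\le\delta\,\Phi(Q_k)$. Moreover,
\[
\Phi(Q_k)\le m^{N+1+s}\,\Phi(Q_{k-1})\le C\,H(x).
\]
Lemma \ref{lm:flat} then gives \eqref{oscW} for the remaining radii $t\le\rho_k/2$.

\smallskip\noindent
{\it Step 3: conclusion.} Let $W_t$ be the convolution of $W$ with a standard mollifier supported in $B_t$. By \eqref{oscW}, we have $|\nabla W_t|\le C\,H^\theta$ in $Q_0$ for $t$ small. By \eqref{Hr}, $H^\theta\in L^q(Q_0)$. Letting $t\to0$, we find that $W$ is of class $W^{1,q}$ in the interior of $Q_0$, and
\begin{equation}
\label{cubo}
\int_{Q_0}|\nabla W|^q\,dx\le\frac{C\,|Q_0|}{\rho_0^q}\left(\fint_{B_0}|A|\,dx\right)^r+C\int_{B_0}g^r\,dx.
\end{equation}
As $Q_0$ is arbitrary, $W\in W^{1,q}_\loc(\Omega;\R^N)$. Since $|A|^r=|W|^q$, the first term on the right is at most $C\,\rho_0^{-q}\int_{B_0}|W|^q\,dx$. Finally, given $B_\rho\Subset B_R\Subset\Omega$, we consider the cubes of a grid of side $(R-\rho)/(4\sqrt N)$ which meet $B_\rho$. Their balls lie in $B_R$ and have bounded overlap. Summing \eqref{cubo} over these cubes gives \eqref{stima}.
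\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
For $s=(p-2)/p$ we have $1+s=2/p'$, and \eqref{range} reads $r<p/(p-2)$. Thus the assertions on $\V$ are a particular case of Theorem \ref{teo:general}.

For the assertion on $\nabla U$ we use a theorem of Mironescu \cite{Mi}: if $0<\beta<1<q<\infty$ and $\psi\in W^{1,q}(\R^N)$, then $|\psi|^\beta\in W^{\beta,q/\beta}(\R^N)$. Take $\beta=2/p$, so that $q/\beta=(p-1)\,r$ and $\nabla U=|\V|^{\beta-1}\,\V$. By \eqref{potenze}, used first for vectors and then for scalars,
\[
\begin{split}
|\nabla U(x)-\nabla U(y)|&\le C\sum_{i=1}^N\big(|\V_i(x)|+|\V_i(y)|\big)^{\beta-1}\,|\V_i(x)-\V_i(y)|\\
&\le C\sum_{i=1}^N\sum_\pm\big|\V_i^\pm(x)^\beta-\V_i^\pm(y)^\beta\big|.
\end{split}
\]
We conclude by applying Mironescu's theorem to $\zeta\,\V_i^\pm$, where $\zeta$ is a cut-off function.
\end{proof}

\section{Two examples}
\label{sec:5}

We justify Remark \ref{oss:sharp}. Let $0<s<1$, $r\ge1$, $q=(1+s)\,r$ and $\theta=1/(1+s)$. For $F\in C^1(\R)$, the function $U(x)=\int_0^{x_1}|F|^{p'-2}\,F\,dt$ solves \eqref{plap} in $\R^N$, with
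\[
f(x)=-F'(x_1)\qquad \mbox{ and }\qquad V_s(\nabla U)=\big(|F|^{\theta-1}\,F\big)(x_1)\,\mathbf{e}_1.
\]

\subsection{The range of exponents}
Take $F(t)=-t$. Then $f\equiv1$, while $|\nabla V_s(\nabla U)|=\theta\,|x_1|^{\theta-1}$ is not in $L^{1+1/s}_\loc$. Hence the restriction $r<1/s$ is necessary.

\subsection{The assumption on the right-hand side}
Let $\phi\not\equiv0$ be smooth, $1-$periodic and equal to zero near the integers. Let $I_j=[t_j,t_{j+1})$, $j\ge1$, be consecutive intervals of length
\[
|I_j|=2^{-j}\,\lceil2^j/j^2\rceil\simeq j^{-2}.
\]
Their union is bounded. We define
\[
F=\sum_{j\ge1}F_j,\qquad F_j(t)=j^\frac1r\,2^{-j(1+s)}\,\phi\big(2^j(t-t_j)\big)\,1_{I_j}(t).
\]
Each $F_j$ is smooth, and the series converges in $C^1(\R)$. If $|F|^{\theta-1}F$ belonged to $W^{1,q}(\R)$, by scaling we would have, for some $c>0$,
\[
\int_\R\big|(|F|^{\theta-1}F)'\big|^q\,dt=c\sum_{j\ge1}j\,|I_j|=\infty.
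\]
Thus $V_s(\nabla U)\notin W^{1,q}_\loc(\R^N;\R^N)$.

On the other hand, for $1\le b\le\infty$ we have
\[
\|F_j'\|_{L^b}+2^{-j}\,\|F_j''\|_{L^b}\le C\,2^{-js}\,j^{\frac1r-\frac2b}.
\]
Therefore, for $0<|h|\le1/2$,
\[
\|F'(\cdot+h)-F'\|_{L^b}\le C\sum_{j\ge1}\min\{1,2^j|h|\}\,2^{-js}\,j^{\frac1r-\frac2b}\le C\,|h|^s\left(\log\frac{1}{|h|}\right)^{\frac1r-\frac2b}.
\]
We take in turn $b=\infty$, $b<r$ and $b=r$. We find that $f$ belongs locally to
\[
C^{0,\sigma}\ \mbox{ for all }\sigma<s,\qquad W^{s,b}\ \mbox{ for all }1\le b<r,\qquad B^s_{r,d}\ \mbox{ for all }d>r.
\]
None of these conditions is thus sufficient for $V_s(\nabla U)\in W^{1,q}_\loc$. The second one, used with a larger value of $r$, shows that the exponent $q$ in our theorems cannot be increased.

\appendix

\section{Proof of Theorem \ref{teo:divcurl}}
\label{sec:A}

\subsection{A decomposition}
The following lemma takes the place of the Calder\'on-Zygmund decomposition. Compare with \cite{OSS} and \cite[Section 1.3]{DKM}.

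\begin{lemma}
\label{lm:obstacle}
Let $G\in C^\infty_0(\R^N;\R^n)$ and $\lambda,\eps>0$. There exist $Z\in W^{2,2}(\R^N;\R^n)$ and $\Gamma\in L^2(\R^N;\R^n)$ such that
\[
G=\Gamma+\eps\,Z-\Delta Z,\qquad |\Gamma|\le\lambda\ \mbox{ a.e.},
\]
and such that, with $E=\{Z\ne0\}$,
\[
|\Gamma|=\lambda\ \mbox{ a.e. in }E,\qquad \lambda\,|E|\le\int_E|G|\,dx.
\]
\end{lemma}
\begin{proof}
For $\eta>0$, the function $J_\eta(y)=\sqrt{\eta^2+|y|^2}-\eta$ is convex on $\R^n$. Its gradient $N_\eta(y)=y/\sqrt{\eta^2+|y|^2}$ is Lipschitz and vanishes at the origin. For every $Y\in W^{1,2}(\R^N;\R^n)$ we thus have $N_\eta(Y)\in W^{1,2}$ and, by convexity,
\begin{equation}
\label{kato}
\int\Big(\eps\,\langle Y,N_\eta(Y)\rangle+\langle\nabla Y,\nabla(N_\eta(Y))\rangle\Big)\,dx\ge0.
\end{equation}
Let $Z_\eta$ be the minimizer in $W^{1,2}(\R^N;\R^n)$ of
\[
Y\mapsto\int\left(\frac12\,|\nabla Y|^2+\frac\eps2\,|Y|^2+\lambda\,J_\eta(Y)-\langle G,Y\rangle\right)dx.
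\]
It solves $\Gamma_\eta+\eps\,Z_\eta-\Delta Z_\eta=G$, where $\Gamma_\eta=\lambda\,N_\eta(Z_\eta)$. Testing with $\Gamma_\eta$ and using \eqref{kato}, we get $\|\Gamma_\eta\|_{L^2}\le\|G\|_{L^2}$. Hence $Z_\eta$ is bounded in $W^{2,2}$, uniformly in $\eta$. Along a sequence $\eta\to0$, we have $Z_\eta\to Z$ weakly in $W^{2,2}$ and almost everywhere, and $\Gamma_\eta\to\Gamma$ weakly in $L^2$. The equation and the bound $|\Gamma|\le\lambda$ pass to the limit. By the pointwise convergence, $\Gamma=\lambda\,Z/|Z|$ almost everywhere in $E$.

Finally, we test the limit equation with $N_\eta(Z)$. By \eqref{kato},
\[
\lambda\int_E\frac{|Z|}{\sqrt{\eta^2+|Z|^2}}\,dx\le\int_E|G|\,dx,
\]
and we let $\eta\to0$ by monotone convergence.
\end{proof}

\subsection{A class of multipliers}
Let $P(\xi)$ be a real $k\times n$ matrix whose entries are homogeneous quadratic polynomials in $\xi\in\R^N$, and suppose that
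\begin{equation}
\label{simbolo}
|P(\xi)\,y|\le|\xi|^2\,|y|,\qquad \xi\in\R^N,\ y\in\R^n.
\end{equation}
For $\eps>0$, let $T_\eps$ be the Fourier multiplier with symbol $P(\xi)/(\eps+|\xi|^2)$. It is a contraction in $L^2$, and it maps real Schwartz functions to real Schwartz functions.

\begin{prop}
\label{prop:mult}
For every $1<t<\infty$ and every $G\in C^\infty_0(\R^N;\R^n)$ we have
\[
\|T_\eps G\|_{L^t}\le\max\left\{t-1,\,\frac{1}{t-1}\right\}\|G\|_{L^t}.
\]
\end{prop}
\begin{proof}
The transpose of $P$ also satisfies \eqref{simbolo}. By duality, it is thus enough to consider $1<t<2$. For $\lambda>0$ and $a,b\ge0$ we set
\[
L_\lambda(a,b)=\left\{\begin{array}{ll}b^2-a^2,&\mbox{ if }a+b\le\lambda,\\ \lambda^2-2\,\lambda\,a,&\mbox{ if }a+b>\lambda.\end{array}\right.
\]
Since $\lambda^2-2\,\lambda\,a=(\lambda-a)^2-a^2$, we have
\begin{equation}
\label{L}
L_\lambda(a,b)\le\lambda^2-2\,\lambda\,a\ \mbox{ for all }a,b,\qquad L_\lambda(a,b)\le b^2-a^2\ \mbox{ if }a\le\lambda.
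\end{equation}
Let $Z,\Gamma$ and $E$ be given by Lemma \ref{lm:obstacle}. The function $T_\eps G-T_\eps\Gamma=T_\eps(\eps\,Z-\Delta Z)$ has Fourier transform $P(\xi)\,\widehat Z(\xi)$, so it is a linear combination of second derivatives of $Z$. As $Z\in W^{2,2}$, these vanish almost everywhere on $\{Z=0\}$. Therefore
\[
G=\Gamma\qquad \mbox{ and }\qquad T_\eps G=T_\eps\Gamma\qquad \mbox{ a.e. in }\R^N\setminus E.
\]
We use the first inequality of \eqref{L} in $E$, and the second one outside $E$. This gives
\[
\begin{split}
\int L_\lambda(|G|,|T_\eps G|)\,dx&\le\lambda^2\,|E|-2\,\lambda\int_E|G|\,dx+\int_{\R^N\setminus E}\big(|T_\eps\Gamma|^2-|\Gamma|^2\big)\,dx\\
&\le-\lambda^2\,|E|+\int_{\R^N\setminus E}\big(|T_\eps\Gamma|^2-|\Gamma|^2\big)\,dx\\
&\le\|T_\eps\Gamma\|_{L^2}^2-\|\Gamma\|_{L^2}^2\le0.
\end{split}
\]
Let $K=1/(t-1)$. A direct computation shows that
\[
\int_0^\infty\lambda^{t-3}\,L_\lambda(a,b)\,d\lambda=\frac{2}{t\,(2-t)}\,(a+b)^{t-1}\,(b-K\,a),
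\]
and that the same integral with $|L_\lambda|$ is at most $C\,(a+b)^t$. By Fubini's theorem,
\[
\int\big(|G|+|T_\eps G|\big)^{t-1}\,\big(|T_\eps G|-K\,|G|\big)\,dx\le0.
\]
The conclusion now follows from Burkholder's inequality \cite{Bu}
\begin{equation}
\label{burk}
b^t-K^t\,a^t\le t^{2-t}\,(a+b)^{t-1}\,(b-K\,a),\qquad a,b\ge0.
\end{equation}
To check \eqref{burk}, take $a=1-b$ and let $\psi(b)$ be the right-hand side minus the left-hand side. Then $\psi(1/t)=\psi'(1/t)=0$, and $\psi''$ is increasing on $(0,1)$ and positive at $1/t$. So $\psi$ is first concave and then convex, and it is nonnegative on the interval of convexity. It remains to see that $\psi(0)\ge0$. This amounts to $(t-1)\log(t-1)+(2-t)\log t\le0$, which follows from $\log x\le x-1$.
\end{proof}

\subsection{Conclusion}
For $\xi,y\in\R^N$ we set
\[
\mathsf{d}(\xi)\,y=\Big(\langle\xi,y\rangle,\ (\xi_i\,y_j-\xi_j\,y_i)_{i<j}\Big),\qquad \mathsf{g}(\xi)\,y=y\otimes\xi.
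\]
The symbols of $\D$ and $\nabla$ are $i\,\mathsf{d}(\xi)$ and $i\,\mathsf{g}(\xi)$. By Lagrange's identity, $|\mathsf{d}(\xi)\,y|=|\xi|\,|y|=|\mathsf{g}(\xi)\,y|$. Hence the matrix $P(\xi)=\mathsf{g}(\xi)\,\mathsf{d}(\xi)^T$ satisfies \eqref{simbolo}, and $P(\xi)\,\mathsf{d}(\xi)=|\xi|^2\,\mathsf{g}(\xi)$. For $X\in C^\infty_0(\R^N;\R^N)$, the function $T_\eps\D X$ thus has Fourier transform
\[
\frac{|\xi|^2}{\eps+|\xi|^2}\,\widehat{\nabla X}(\xi),
\]
and it converges to $\nabla X$ in $L^2$ as $\eps\to0$. Theorem \ref{teo:divcurl} follows from Proposition \ref{prop:mult} with $t=q$ and Fatou's lemma. \qed

\end{document}
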